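\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{df}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{rmq}{Remark}
\numberwithin{equation}{section}

\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bphi}{\bm{\varphi}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Low Mach number limit for compressible Navier--Stokes equations with entropy transport: large entropy variations and ill-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} We study the low Mach number limit of global weak solutions to the compressible Navier--Stokes system with entropy transport. The data are large and ill-prepared, and the entropy is only bounded and measurable, with variations of order one. We prove that every limit solves the inhomogeneous incompressible Navier--Stokes equations with an additional force $\vr\nabla\Phi$, where $\Phi$ is the kinetic energy per unit mass of the surviving sound. We then show that $\Phi=0$, and that the velocities converge strongly, in several situations. In the plane this holds for every entropy that is constant outside a bounded set. In two and three dimensions it holds for multi-phase entropies in every container with a flat piece of wall, and in the whole space if the entropy is constant outside a bounded set.

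\section{Introduction}

We consider a viscous gas whose entropy is carried by the flow, in the regime where the Mach number $\ep$ is small. In dimension $d=2,3$ the motion is governed by
\begin{subequations}\label{sys}
\begin{equation}
\partial_t\vr+\dv(\vr\bu)=0,
\end{equation}
\begin{equation}
\partial_t s+\bu\cdot\nabla s=0,
\end{equation}
\begin{equation}
\partial_t(\vr\bu)+\dv(\vr\bu\otimes\bu)+\frac1{\gamma\ep^2}\nabla\big(\vr^\gamma{\cal T}(s)\big)=\mu\Delta\bu+(\mu+\lambda)\nabla\dv\bu,
\end{equation}
\end{subequations}
with $\bu=\bm 0$ on the boundary. Here $\vr$ is the density, $\bu$ the velocity, $s$ the entropy, and ${\cal T}$ is smooth, positive and strictly monotone. Throughout the paper
\[
\gamma>\frac d2,\qquad \mu>0,\qquad 3\lambda+2\mu>0 .
\]
The model appears in Lions' book \cite{Li2}, and its weak stability was studied by Mich\'alek \cite{Mi}. Global weak solutions were constructed by Maltese, Mich\'alek, Mucha, Novotn\'y, Pokorn\'y and Zatorska \cite{MMMNPZ}. Much of the interest in (\ref{sys}) comes from small $\ep$, since the sound-proof models of meteorology are derived from it, see \cite{FKNZ}.

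As in \cite{MMMNPZ} we use the variables $Z=\vr{\cal T}(s)^{1/\gamma}$ and $\zeta={\cal T}(s)^{-1/\gamma}$. Then $\vr=\zeta Z$, the function $Z$ solves the continuity equation, and $\zeta$ is transported. Formally $Z\to1$ as $\ep\to0$, and one expects the inhomogeneous incompressible system
\begin{equation}\label{ins}
\partial_t\vr+\dv(\vr\bu)=0,\qquad \dv\bu=0,\qquad
\partial_t(\vr\bu)+\dv(\vr\bu\otimes\bu)+\nabla\Pi=\mu\Delta\bu .
\end{equation}
For ill-prepared data, however, the velocity contains sound waves of amplitude one. To leading order they solve
\begin{equation}\label{wave}
\ep\vr\,\partial_t\bv+\nabla r=0,\qquad \ep\,\partial_tr+\dv\bv=0 .
\end{equation}
The coefficient $\vr$ in (\ref{wave}) is one of the unknowns. It depends on time, and for weak solutions it has no regularity in space.

For constant entropy, (\ref{wave}) has constant coefficients and the limit of weak solutions is well understood. Lions and Masmoudi \cite{LM} observed that the sound contributes only a gradient to the momentum equation. Strong convergence follows from dispersion in the whole space \cite{DG}, and from boundary layer damping in generic bounded domains \cite{DGLM}. Entropy variations that vanish with $\ep$ can be treated by related methods, see \cite{FKNZ,FN}.

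For entropy variations of order one, the results we know for ill-prepared data concern regular solutions. M\'etivier and Schochet \cite{MS1} justified the limit for the Euler equations in $\R^d$ on a short time interval. Alazard extended their theorem to exterior domains \cite{Al1} and to the Navier--Stokes equations \cite{Al2}. For strong solutions of (\ref{sys}) in critical spaces see \cite{LNW}. When the waves cannot escape, the formal analyses of Bresch, Desjardins, Grenier and Lin \cite{BDGL} and of M\'etivier and Schochet \cite{MS2} predict that they exert a force which is not a gradient. The moving eigenvalues of (\ref{wave}) may cross, and this has been the main obstacle to a justification in several dimensions. We are not aware of a convergence theorem for global weak solutions with such data, nor of one in a bounded multi-dimensional container for any class of solutions.

We prove three theorems. Theorem \ref{thm1} holds for every bounded entropy. It shows that the limit solves (\ref{ins}) with an additional force $\vr\nabla\Phi$, which has the form predicted in \cite{BDGL,MS2}. No hypothesis on the spectrum is needed. Theorems \ref{thm2} and \ref{thm3} show that $\Phi=0$, so that the limit solves (\ref{ins}) on an arbitrarily long time interval. The first of them concerns arbitrary entropies in two dimensions. The second concerns entropies whose values lie in a null set, for instance finitely many phases of arbitrary shape, in two and three dimensions. Remark \ref{open} lists what we do not prove.

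The proof does not follow individual waves. We study the two-point correlation of the oscillations, which is a compact operator at almost every time. It commutes with the acoustic operator frozen at that time, and so it is a sum over eigenfunctions. This correlation is a simplified form, without a frequency variable, of the defect measures of G\'erard \cite{Ge} that were used in \cite{MS1}. Viscosity forces the velocities of these eigenfunctions to lie in $W^{1,2}_0$, which is a very restrictive condition when $\vr$ is rough. The rest of the work consists in excluding such eigenfunctions using only those properties of $\vr$ that survive transport by a Sobolev vector field.

Section \ref{s2} contains the definitions and the main results, and Section \ref{s3} the tools. The density is treated in Section \ref{s4}. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}.

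\section{Weak solutions, convergence results}\label{s2}

\subsection{Weak solutions to system (\ref{sys})}

Let $\Omega$ be a bounded Lipschitz domain in $\R^d$, a half-space, or $\R^d$. We solve (\ref{sys}) in bounded smooth domains $\Omega_\ep\subset\Omega$, such that each compact subset of $\Omega$ lies in $\Omega_\ep$ for small $\ep$. No rate is imposed. If $\Omega$ is bounded and smooth, one may take $\Omega_\ep=\Omega$.

Fix $T>0$ and a measurable function $\zeta_0$ with
\begin{equation}\label{zeta0}
0<\vr_\star\le\zeta_0\le\vr^\star<\infty\quad\text{in }\Omega .
\end{equation}
Put
\[
H(Z)=\frac{Z^\gamma-1-\gamma(Z-1)}{\gamma(\gamma-1)} .
\]
The remaining data $Z_{0,\ep}\ge0$ and $\bu_{0,\ep}$, with $\vr_{0,\ep}=\zeta_0Z_{0,\ep}$, are only required to satisfy
\begin{equation}\label{data}
\begin{gathered}
E_{0,\ep}=\int_{\Omega_\ep}\Big(\frac12\vr_{0,\ep}|\bu_{0,\ep}|^2+\frac1{\ep^2}H(Z_{0,\ep})\Big)\dx\to E_0<\infty,\\
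\vr_{0,\ep}\bu_{0,\ep}\to\bm m_0\quad\text{in }{\cal D}'(\Omega).
\end{gathered}
\end{equation}
For example, one may take $Z_{0,\ep}=1+\ep r_0$ and $\bu_{0,\ep}=\bu_0$, with any $r_0\in L^2\cap L^\infty$ and $\bu_0\in L^2$.

\begin{df}\label{def1}
A weak solution of (\ref{sys}) in $\Omega_\ep$ is a triple $(Z,\zeta,\bu)$ with
\[
Z,\zeta\in C([0,T];L^1(\Omega_\ep)),\quad Z\ge0,\quad \vr_\star\le\zeta\le\vr^\star,\quad \bu\in L^2(0,T;W^{1,2}_0(\Omega_\ep;\R^d)),
\]
such that $Z(0)=Z_{0,\ep}$, $\zeta(0)=\zeta_0$ and, with $\vr=\zeta Z$, the following holds.
\begin{description}
\item{(i)} After extension of $Z$ and $\bu$ by zero,
\[
\partial_tb(Z)+\dv(b(Z)\bu)+\big(Zb'(Z)-b(Z)\big)\dv\bu=0\quad\text{in }{\cal D}'((0,T)\times\R^d)
\]
for $b(z)=z$, and for every $b\in C^1$ whose derivative vanishes for large $z$.
\item{(ii)} For all $\varphi\in C^\infty_c((0,T)\times\R^d)$,
\[
\int_0^T\!\!\int_{\Omega_\ep}\zeta\big(\partial_t\varphi+\dv(\varphi\bu)\big)\dx\dt=0 .
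\]
\item{(iii)} For all $\bphi\in C^\infty_c([0,T)\times\Omega_\ep;\R^d)$,
\begin{multline*}
\int_0^T\!\!\int_{\Omega_\ep}\Big(\vr\bu\cdot\partial_t\bphi+\vr\bu\otimes\bu:\nabla\bphi+\frac{Z^\gamma}{\gamma\ep^2}\dv\bphi\Big)\dx\dt
+\int_{\Omega_\ep}\vr_{0,\ep}\bu_{0,\ep}\cdot\bphi(0)\dx\\
=\int_0^T\!\!\int_{\Omega_\ep}\big(\mu\nabla\bu:\nabla\bphi+(\mu+\lambda)\dv\bu\dv\bphi\big)\dx\dt .
\end{multline*}
\item{(iv)} For a.a. $t\in(0,T)$,
\begin{equation}\label{energy}
\int_{\Omega_\ep}\Big(\frac12\vr|\bu|^2+\frac{H(Z)}{\ep^2}\Big)(t)\dx+\int_0^t\!\!\int_{\Omega_\ep}\big(\mu|\nabla\bu|^2+(\mu+\lambda)(\dv\bu)^2\big)\le E_{0,\ep}.
\end{equation}
\end{description}
\end{df}

Such solutions exist by \cite[Theorems 2 and 3, Remark 1]{MMMNPZ}; the two theorems are proved there for one and the same limit of approximations. The constant in front of the pressure is absorbed by rescaling $Z$. The affine part of $H$ may be added to the energy because $\int Z\dx$ is conserved. Strong continuity in time is a standard consequence of renormalization.

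Our results apply to \emph{every} family $(Z_\ep,\zeta_\ep,\bu_\ep)$ of weak solutions. We extend $\zeta_0$ to $\R^d$ by a constant in $[\vr_\star,\vr^\star]$. Outside $\Omega_\ep$ we put $Z_\ep=1$, $\zeta_\ep=\zeta_0$ and $\bu_\ep=\bm0$. Conditions (i) and (ii) then hold on $\R^d$ for the extended functions.

\subsection{The limit system}

\begin{df}\label{def2}
Let $\vr$ be measurable on $\Omega$ with $\vr_\star\le\vr\le\vr^\star$. A \emph{mode} of $\vr$ is a nonzero field $\bv\in W^{1,2}_0(\Omega;\R^d)$ such that, for some $\omega>0$,
\begin{equation}\label{mode}
\nabla\dv\bv+\omega^2\vr\bv=\bm0\quad\text{in }{\cal D}'(\Omega).
\end{equation}
\end{df}

A mode is thus a standing wave of (\ref{wave}) that has finite viscous dissipation and does not slip at the wall.

\begin{thm}\label{thm1}
Assume (\ref{zeta0}) and (\ref{data}). Along a subsequence,
\begin{gather*}
\vr_\ep\to\vr\ \text{ in }L^\infty(0,T;L^\gamma_\loc(\R^d)),\qquad \zeta_\ep\to\vr\ \text{ in }C([0,T];L^2_\loc(\R^d)),\\
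\bu_\ep\to\bu\ \text{ weakly in }L^2(0,T;W^{1,2}_0(\Omega;\R^d)),\\
\tfrac12|\bu_\ep-\bu|^2\to\Phi\ \text{ weakly in }L^1(0,T;L^1_\loc(\R^d)),
\end{gather*}
where $\Phi\in L^\infty(0,T;L^1(\Omega))\cap L^2(0,T;W^{1,1}(\Omega))$. The limit has the following properties.
\begin{description}
\item{(i)} $\dv\bu=0$, $\partial_t\vr+\dv(\vr\bu)=0$ and $\vr(0)=\zeta_0$.
\item{(ii)} For every solenoidal $\bphi\in C_c^\infty([0,T)\times\Omega;\R^d)$,
\begin{equation}\label{limit}
\int_0^T\!\!\int_\Omega\big(\vr\bu\cdot\partial_t\bphi+\vr\bu\otimes\bu:\nabla\bphi-\mu\nabla\bu:\nabla\bphi+\vr\nabla\Phi\cdot\bphi\big)\dx\dt+\int_\Omega\bm m_0\cdot\bphi(0)\dx=0 .
\end{equation}
\item{(iii)} For a.a. $t$ there is an at most countable, possibly empty, family of modes $\bv_k(t)$ of $\vr(t)$ such that $\Phi(t)=\frac12\sum_k|\bv_k(t)|^2$.
\item{(iv)} For a.a. $t$,
\[
\int_\Omega\vr\Big(\frac12|\bu|^2+\Phi\Big)(t)\dx+\mu\int_0^t\!\!\int_\Omega\Big(|\nabla\bu|^2+\sum_k|\nabla\bv_k|^2\Big)\le E_0 .
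\]
\end{description}
\end{thm}

Up to a gradient, the force $\vr\nabla\Phi$ is formally equal to $-\Phi\nabla\vr$. For constant entropy it disappears, in agreement with \cite{LM}. If $\Phi=0$, then $\bu_\ep\to\bu$ strongly in $L^2(0,T;L^2_\loc(\R^d))$, and $(\vr,\bu)$ is a global weak solution of (\ref{ins}).

\subsection{Convergence to system (\ref{ins})}

In two dimensions the profile of the entropy may be arbitrary.

\begin{thm}\label{thm2}
Let $d=2$ and assume (\ref{zeta0}), (\ref{data}) and one of the following conditions.
\begin{description}
\item{(a)} $\Omega$ is the plane or a half-plane, and $\zeta_0$ is constant outside a bounded set.
\item{(b)} Near one of its boundary points $\Omega$ coincides with a sector of aperture
$\alpha<\frac\pi2\sqrt{\vr_\star/\vr^\star}$.
\end{description}
Then $\Phi=0$ in Theorem \ref{thm1}. Hence the velocities converge strongly and the limit solves (\ref{ins}).
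\end{thm}

Condition (b) holds, for instance, in every triangle if $\vr^\star/\vr_\star<9/4$.

We say that a function has \emph{null range} if almost all its values lie in a Borel subset of $\R$ of Lebesgue measure zero. We say that $\partial\Omega$ has a \emph{flat piece} if $\Omega\cap B$ is a half-ball for some ball $B$ centred on $\partial\Omega$.

\begin{thm}\label{thm3}
Let $d=2$ or $3$. Assume (\ref{zeta0}), (\ref{data}), that $\zeta_0$ has null range, and one of the following conditions.
\begin{description}
\item{(a)} $\partial\Omega$ has a flat piece.
\item{(b)} $\Omega=\R^d$ and $\zeta_0$ is constant outside a bounded set.
\end{description}
Then $\Phi=0$ in Theorem \ref{thm1}. Hence the velocities converge strongly and the limit solves (\ref{ins}).
\end{thm}

\begin{rmq}
Theorem \ref{thm3} covers any finite or countable number of phases, with arbitrary contrast, occupying arbitrary measurable sets. Null range is also a generic property in $L^\infty$ in the sense of Baire. Indeed, the functions whose essential range has measure less than $1/n$ form an open set, and this set contains all simple functions. Some condition on a bounded $\Omega$ is needed to exclude modes: in a ball, a constant density has radial modes, cf. \cite{DGLM}.
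\end{rmq}

\begin{rmq}\label{open}
We do not prove that $\Phi=0$ in three dimensions for entropies whose range is not null. Unique continuation is then not available, since for rough matrix coefficients there are even compactly supported eigenfunctions \cite{Fi}. When $\Phi\ne0$ we do not derive an evolution equation for it. Finally, the constant $E_0$ in (iv) includes the initial acoustic energy.
\end{rmq}

\section{Auxiliary results}\label{s3}

We write $B_r(x)$ for balls, $B_r=B_r(0)$, and $\|\cdot\|$ for the norm of $L^2(\R^d)$. By $j_\delta$ we denote a standard mollifier supported in $B_\delta$. The first lemma collects facts from DiPerna and Lions \cite{DL}.

\begin{lm}\label{lDL}
Let $\bu\in L^2(0,T;W^{1,2}(\R^d;\R^d))$ and $B\in C^1(\R)$.
\begin{description}
\item{(a)} If $\eta,\zeta$ are bounded, $\partial_t\eta+\dv(\eta\bu)=f\in L^1_\loc$ and $\partial_t\zeta+\bu\cdot\nabla\zeta=0$, then
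$\partial_t(\eta B(\zeta))+\dv(\eta B(\zeta)\bu)=fB(\zeta)$.
\item{(b)} Let $\dv\bu=0$. For bounded $\vr_0$, the continuity equation has a unique bounded weak solution with datum $\vr_0$. It belongs to $C([0,T];L^2_\loc)$ and satisfies $\vr(t,X_t(x))=\vr_0(x)$ a.e. Here the maps $X_t$ preserve Lebesgue measure, do not depend on $\vr_0$, and satisfy $X_t(x)=x+\int_0^t\bu(\tau,X_\tau(x))\,{\rm d}\tau$ for a.a. $x$.
\item{(c)} If $\bm b\in W^{1,2}_\loc$, $\vr$ is bounded and $\dv(\vr\bm b)=0$ in an open set, then
$\dv(B(\vr)\bm b)+(\vr B'(\vr)-B(\vr))\dv\bm b=0$ there.
\end{description}
\end{lm}

\begin{lm}\label{lcomm}
Let $A$ be a skew-adjoint operator on a real separable Hilbert space, and let $C$ be compact, symmetric and nonnegative. Suppose that
\begin{equation}\label{lyap}
\langle CAF,G\rangle+\langle CF,AG\rangle=0
\end{equation}
for all $F,G$ in a core of $A$. Then $C=\sum_k\lambda_k\langle\cdot,e_k\rangle e_k$, where $\lambda_k>0$, the $e_k\in D(A^2)$ are orthonormal, and $A^2e_k=-\omega_k^2e_k$ with $\omega_k\ge0$.
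\end{lm}

\begin{proof}
Identity (\ref{lyap}) extends to $F,G\in D(A)$. It shows that $\langle Ce^{\sigma A}F,e^{\sigma A}G\rangle$ does not depend on $\sigma\in\R$, so $C$ commutes with the group $e^{\sigma A}$. Each eigenspace of $C$ with a positive eigenvalue is finite dimensional and invariant under the group. Hence it lies in $D(A)$ and $A$ acts on it as an antisymmetric matrix. It remains to diagonalize $A^2$ on each of these spaces.
\end{proof}

We need three known forms of unique continuation. Part (a) is classical, see \cite[Section 17.2]{Ho}. Part (b) is a special case of the theorems of Ionescu and Jerison \cite{IJ} and of Koch and Tataru \cite{KT}. Part (c) is the planar three-spheres inequality for measurable coefficients, see \cite[Theorem 1.10]{ARRV}.

\begin{lm}\label{lUC}
\begin{description}
\item{(a)} Let $V$ be bounded, and let $w\in W^{1,2}_\loc$ solve $\Delta w+Vw=0$ in a connected open set. If $w$ vanishes on a ball, then $w=0$.
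\item{(b)} Let $k>0$, and let $V\in L^\infty(\R^3)$ vanish outside a set of finite measure. If $w\in W^{1,2}(\R^3)$ solves $\Delta w+k^2w+Vw=0$, then $w=0$.
\item{(c)} Let $d=2$, let $a$ be measurable with $0<a_\star\le a\le a^\star$, and let $q\in W^{1,2}$ solve $\dv(a\nabla q)+\omega^2q=0$ in $B_{3r}(x)$. Then
\[
\|q\|_{L^2(B_{2r}(x))}\le C\|q\|^\theta_{L^2(B_r(x))}\|q\|^{1-\theta}_{L^2(B_{3r}(x))},
\]
where $C$ and $\theta\in(0,1)$ depend only on $a_\star,a^\star,\omega,r$. In particular, a solution in a connected open set that vanishes on a disc is zero.
\end{description}
\end{lm}

The last tool is the Carleman inequality of \cite[Proposition 14.7.1]{Ho}. We include the short proof in the plane.

\begin{lm}\label{lCar}
Let $k,\tau>0$, and let $z$ be a real Schwartz function on $\R^2$ that vanishes near the origin. Then
\[
2k\sqrt\tau\,\big\||x|^\tau z\big\|\le\big\||x|^{\tau+1}(\Delta+k^2)z\big\| .
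\]
\end{lm}

\begin{proof}
Use polar coordinates $(e^\sigma,\phi)$ and put $y=e^{\tau\sigma}z$. The square of the right-hand side is
$\int|Sy-2\tau\partial_\sigma y|^2\,{\rm d}\sigma{\rm d}\phi$, where $S=\partial_\sigma^2+\partial_\phi^2+\tau^2+k^2e^{2\sigma}$. This is at least
$-4\tau\int Sy\,\partial_\sigma y=4\tau k^2\int e^{2\sigma}y^2$, which is the square of the left-hand side.
\end{proof}

\section{Uniform estimates and convergence of the density}\label{s4}

Let $M_\ep(t)=\{x:|Z_\ep(t,x)-1|\ge\frac12\}$. The function $H$ is bounded below by $c(Z-1)^2$ when $|Z-1|<\frac12$, and by $c(1+Z^\gamma)$ otherwise. Therefore (\ref{energy}) gives, uniformly in time,
\begin{equation}\label{res}
\int_{M_\ep}(1+Z_\ep^\gamma)\dx\le C\ep^2,
\end{equation}
and shows that
\begin{equation}\label{U}
U_\ep=1_{\Omega\setminus M_\ep}\Big(\bu_\ep,\frac{Z_\ep-1}\ep\Big)\quad\text{is bounded in }L^\infty(0,T;L^2(\Omega;\R^{d+1})).
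\end{equation}
In particular $Z_\ep\to1$ in $L^\infty(0,T;L^\gamma_\loc)$. Moreover,
\begin{equation}\label{ures}
\|1_{M_\ep}\bu_\ep\|\le|M_\ep|^{1/4}\|\bu_\ep\|_{L^4}\le C\ep^{1/2}\|\bu_\ep\|_{W^{1,2}} .
\end{equation}
Together with (\ref{energy}) and (\ref{U}), this bounds $\bu_\ep$ in $L^2(0,T;W^{1,2}(\R^d))$. We pass to a subsequence along which $\bu_\ep\to\bu$ weakly in this space and $U_\ep\to U=(\bu,r)$ weakly-$\star$. The continuity equation for $Z_\ep$ gives $\dv\bu=0$ in $\R^d$.

Let $\vr$ be the solution of Lemma \ref{lDL}(b) with datum $\zeta_0$. Choose $b\in C^1$ with $b(z)=z$ on $[0,2]$ and $b'(z)=0$ for large $z$, and put $\eta_\ep=b(Z_\ep)$. Then $\sup_t\|\eta_\ep-1\|\le C\ep$ and
\[
\partial_t\eta_\ep+\dv(\eta_\ep\bu_\ep)=f_\ep,\qquad |f_\ep|\le C1_{M_\ep}|\dv\bu_\ep| .
\]
By (\ref{res}), $f_\ep\to0$ in $L^1((0,T)\times\R^d)$. By Lemma \ref{lDL}(a), the bounded functions $y^n_\ep=\eta_\ep\zeta_\ep^n$, $n=1,2$, satisfy
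\[
\partial_ty^n_\ep+\dv(y^n_\ep\bu_\ep)=f_\ep\zeta_\ep^n .
\]
Along a subsequence they converge weakly in $L^2_\loc$, uniformly in time, to functions $y^n$ with $y^n(0)=\zeta_0^n$. The convergence is then strong in $L^2(0,T;W^{-1,2}_\loc)$, so $y^n_\ep\bu_\ep\to y^n\bu$ in distributions.

Thus $y^n$ solves the continuity equation with velocity $\bu$, and Lemma \ref{lDL}(b) gives $y^1=\vr$ and $y^2=\vr^2$. Since $\vr\in C([0,T];L^2_\loc)$, we conclude that
\begin{equation}\label{rhoconv}
\zeta_\ep\to\vr\ \text{ in }C([0,T];L^2_\loc),\qquad \vr_\ep\to\vr\ \text{ in }L^\infty(0,T;L^\gamma_\loc).
\end{equation}
This proves part (i) of Theorem \ref{thm1}. Because $\gamma>d/2$, the space $W^{1,2}$ embeds into $L^{2\gamma/(\gamma-1)}$. Hence
\begin{equation}\label{replace}
\begin{gathered}
(\vr_\ep-\vr)\bu_\ep\to\bm 0,\quad (Z_\ep-1)\bu_\ep\to\bm0\quad\text{in }L^2(0,T;L^1_\loc),\\
(\vr_\ep-\vr)|\bu_\ep|^2\to0\quad\text{in }L^1(0,T;L^1_\loc).
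\end{gathered}
\end{equation}

\section{Acoustic waves. Proof of Theorem \ref{thm1}}\label{s5}

\subsection{The frozen acoustic operator}

For each $t$ we equip $L^2(\Omega;\R^d\times\R)$ with the scalar product
\[
\langle F,G\rangle_t=\int_\Omega\big(\vr(t)F_1\cdot G_1+F_2G_2\big)\dx ,
\]
and we define
\[
A_tF=\big(\vr(t)^{-1}\nabla F_2,\ \dv F_1\big),\qquad D(A_t)=H_0(\dv)\times W^{1,2}(\Omega).
\]
Here $H_0(\dv)$ is the closure of $C^\infty_c(\Omega;\R^d)$ in the norm $\|F_1\|+\|\dv F_1\|$. The adjoint of $\dv$ on $H_0(\dv)$ is $-\nabla$ on $W^{1,2}(\Omega)$, so $A_t$ is skew-adjoint. The graph norms are equivalent for all $t$, and
\[
{\cal C}=C_c^\infty(\Omega;\R^d)\times C^\infty_c(\R^d)|_\Omega
\]
is a common core.

For $F\in{\cal C}$ and small $\ep$ put
\[
a^F_\ep(t)=\int_\Omega\Big(\vr_\ep\bu_\ep\cdot F_1+\frac{Z_\ep-1}\ep F_2\Big)\dx .
\]
These functions are bounded in $L^\infty(0,T)$. Since $(Z^\gamma-1)/\gamma=Z-1+(\gamma-1)H(Z)$, Definition \ref{def1} gives
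\[
\ep\frac{\rm d}{{\rm d}t}a^F_\ep=\int_\Omega\Big(Z_\ep\bu_\ep\cdot\nabla F_2+\frac{Z_\ep-1}\ep\dv F_1\Big)\dx+\ep R^F_\ep .
\]
The remainder $R_\ep^F$ collects the convective term, the viscous term and the term containing $\ep^{-2}H(Z_\ep)$. It is bounded in $L^2(0,T)$ by (\ref{energy}). Using (\ref{res}), (\ref{ures}) and (\ref{replace}) we obtain
\begin{equation}\label{aF}
a^F_\ep=\langle U_\ep,F\rangle_t+o(1),\qquad \ep\frac{\rm d}{{\rm d}t}a^F_\ep=\langle U_\ep,A_tF\rangle_t+o(1)\qquad\text{in }L^2(0,T).
\end{equation}
In the limit, the second relation yields
\begin{equation}\label{mean}
\langle U,A_tF\rangle_t=0\quad\text{for a.a. }t .
\end{equation}

\subsection{The correlation operator}

Let $W_\ep=U_\ep-U$. By (\ref{U}), the kernels $W_\ep(t,x)\otimes W_\ep(t,y)$ are bounded in $L^\infty(0,T;L^2(\Omega\times\Omega))$. Let $\Gamma(t,x,y)$ be their weak-$\star$ limit along a further subsequence. Define an operator $C_t$ by
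\[
\langle C_tF,G\rangle_t=\int_\Omega\!\int_\Omega\Gamma(t,x,y):\big(\vr G_1,G_2\big)(x)\otimes\big(\vr F_1,F_2\big)(y)\dx\,{\rm d}y .
\]
For a.a. $t$ it is a Hilbert--Schmidt operator, symmetric and nonnegative with respect to $\langle\cdot,\cdot\rangle_t$. For all $F,G\in L^\infty(0,T;L^2)$ we have
\begin{equation}\label{corr}
\langle W_\ep,F\rangle_t\langle W_\ep,G\rangle_t\to\langle C_tF,G\rangle_t\quad\text{weakly-$\star$ in }L^\infty(0,T).
\end{equation}

Take $F,G\in{\cal C}$. The product $a^F_\ep a^G_\ep$ is bounded, so $\ep\frac{\rm d}{{\rm d}t}(a_\ep^Fa_\ep^G)\to0$ in ${\cal D}'(0,T)$. We expand the derivative and use (\ref{aF}), (\ref{mean}) and (\ref{corr}). This gives
\[
\langle C_tA_tF,G\rangle_t+\langle C_tF,A_tG\rangle_t=0\quad\text{for a.a. }t .
\]
Notice that $\vr(t)$ has not been differentiated. By separability, the exceptional set of times can be chosen independently of $F$ and $G$.

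Lemma \ref{lcomm} now applies for a.a. $t$, and gives $\Gamma(t,x,y)=\sum_k\lambda_ke_k(x)\otimes e_k(y)$. Let $\bv_k(t)$ be the velocity component of $\sqrt{\lambda_k}\,e_k$, extended by zero to $\R^d$. We discard those that vanish. The velocity block of $\Gamma$ is
\begin{equation}\label{block}
\sum_k\bv_k(t,x)\otimes\bv_k(t,y).
\end{equation}
The first component of $A_t^2e_k=-\omega_k^2e_k$ reads
\begin{equation}\label{eig}
\nabla\dv\bv_k+\omega_k^2\vr(t)\bv_k=\bm0\quad\text{in }\Omega .
\end{equation}
If $\omega_k=0$, then $A_te_k=0$, and so $\dv\bv_k=0$. The sums over $k$ that appear below are functionals of $\Gamma(t)$. They are therefore measurable in $t$, however the $\bv_k(t)$ are chosen.

\subsection{Regularity of the eigenfunctions}

Put $\bw_\ep=\bu_\ep-\bu$. By (\ref{ures}), it differs from the velocity component of $W_\ep$ by a term that tends to zero in $L^2((0,T)\times\R^d)$.

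Let $L$ be a bounded operator from $L^2(\R^d;\R^d)$ to a Hilbert space with orthonormal basis $(f_i)$, and let $0\le\psi\in L^\infty(0,T)$. By (\ref{block}), for each $i$,
\[
\int_0^T\psi\,(L\bw_\ep,f_i)^2\dt\to\int_0^T\psi\sum_k(L\bv_k,f_i)^2\dt .
\]
Summing over $i$ and using Fatou's lemma, we get
\[
\int_0^T\psi\sum_k\|L\bv_k\|^2\dt\le\liminf_{\ep\to0}\int_0^T\psi\,\|L\bw_\ep\|^2\dt .
\]
For $L={\rm Id}$ this shows that $\sum_k\|\bv_k\|^2\in L^\infty(0,T)$. Next take $L\bv=\nabla(\bv*j_\delta)$ and let $\delta\to0$. We obtain
\begin{equation}\label{H1}
\int_0^T\psi\sum_k\|\nabla\bv_k\|^2\dt\le\liminf_{\ep\to0}\int_0^T\psi\,\|\nabla\bw_\ep\|^2\dt<\infty .
\end{equation}
Thus, for a.a. $t$, each $\bv_k$ belongs to $W^{1,2}(\R^d)$ and vanishes outside $\Omega$. Since the boundary is Lipschitz, $\bv_k\in W^{1,2}_0(\Omega;\R^d)$.

We claim that $\omega_k>0$. Let $F=(\bphi,0)\in{\cal C}$ with $\dv\bphi=0$. Then $\frac{\rm d}{{\rm d}t}a^F_\ep=R_\ep^F$ is bounded in $L^2(0,T)$, so $a_\ep^F$ is compact in $C([0,T])$. By (\ref{aF}), $\langle W_\ep,F\rangle_t\to0$ strongly in $L^2(0,T)$, and (\ref{corr}) gives $\langle C_tF,F\rangle_t=0$. Hence, for a.a. $t$,
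\[
\int_\Omega\vr(t)\bv_k\cdot\bphi\dx=0\quad\text{for all $k$ and all solenoidal }\bphi\in C_c^\infty(\Omega;\R^d).
\]
If $\omega_k=0$, then $\bv_k$ is a solenoidal element of $W^{1,2}_0$. In the domains under consideration it is a limit of such fields $\bphi$, see \cite[Section III.4]{Ga}. Then $\bv_k=\bm0$, which we have excluded. So every $\bv_k(t)$ is a mode of $\vr(t)$.

\subsection{The force exerted by the sound}

Let $g\in L^\infty((0,T)\times\R^d)$ have bounded support. For fixed $\delta$ the kernel
$\int g(t,z)j_\delta(z-x)j_\delta(z-y)\,{\rm d}z$ belongs to $L^\infty(0,T;L^2(\R^d\times\R^d))$. By (\ref{block}),
\[
\int_0^T\!\!\int g\,(\bw_\ep*j_\delta)\otimes(\bw_\ep*j_\delta)\dx\dt\to\int_0^T\!\!\int g\sum_k(\bv_k*j_\delta)\otimes(\bv_k*j_\delta)\dx\dt .
\]
We have $\|\bv-\bv*j_\delta\|\le\delta\|\nabla\bv\|$. By (\ref{H1}), removing the mollifiers changes each side by $O(\delta)$, uniformly in $\ep$. Hence
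\begin{equation}\label{reyn}
\bw_\ep\otimes\bw_\ep\to\sum_k\bv_k\otimes\bv_k\quad\text{weakly in }L^1(0,T;L^1_\loc(\R^d)).
\end{equation}
Taking the trace proves (iii). The stated regularity of $\Phi$ follows from
\[
\|\nabla\Phi\|_{L^1}\le\Big(\sum_k\|\bv_k\|^2\Big)^{1/2}\Big(\sum_k\|\nabla\bv_k\|^2\Big)^{1/2}.
\]
By (\ref{replace}) and (\ref{reyn}),
\begin{equation}\label{conv}
\vr_\ep\bu_\ep\otimes\bu_\ep\to\vr\bu\otimes\bu+\vr\sum_k\bv_k\otimes\bv_k\quad\text{weakly in }L^1(0,T;L^1_\loc(\R^d)).
\end{equation}

\begin{lm}\label{lforce}
If $\bv$ is a mode of $\vr$ and $\bphi\in C_c^\infty(\Omega;\R^d)$ is solenoidal, then
\[
\int_\Omega\vr\,\bv\otimes\bv:\nabla\bphi\dx=\int_\Omega\vr\,\bphi\cdot\nabla\frac{|\bv|^2}2\dx .
\]
\end{lm}

\begin{proof}
Let $q=\dv\bv$. By (\ref{mode}), $q\in W^{1,2}(\Omega)$ and $\omega^2\vr\bv=-\nabla q$. We sum over repeated indices. Since $\dv\bphi=0$,
\[
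\omega^2\int\vr v_iv_j\partial_j\varphi_i=-\int\partial_iq\,v_j\partial_j\varphi_i=\int q\,\partial_iv_j\partial_j\varphi_i .
\]
Since $\partial_j(\partial_iv_j)=\partial_iq\in L^2$, we also have
\[
\omega^2\int\vr\varphi_iv_j\partial_iv_j=-\int\partial_jq\,\varphi_i\partial_iv_j=\int q\,\partial_iv_j\partial_j\varphi_i+\int\bphi\cdot\nabla\frac{q^2}2 .
\]
The last integral vanishes.
\end{proof}

We now pass to the limit in Definition \ref{def1}(iii) with solenoidal $\bphi$. Relations (\ref{replace}), (\ref{conv}) and Lemma \ref{lforce} give (\ref{limit}).

For (iv), we multiply (\ref{energy}) by a nonnegative function of time and integrate. The kinetic energy on bounded sets converges by (\ref{conv}). In the dissipation we write $\nabla\bu_\ep=\nabla\bu+\nabla\bw_\ep$. The cross term tends to zero, and (\ref{H1}) applies to the last term. This completes the proof of Theorem \ref{thm1}.

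\section{Arbitrary entropies in two dimensions. Proof of Theorem \ref{thm2}}\label{s6}

By Theorem \ref{thm1}(iii), it is enough to show that $\vr(t)$ has no modes. Fix $t$, suppose that $\bv$ is a mode, and put $q=\dv\bv$ and $a=1/\vr(t)$. Then $q\in W^{1,2}(\Omega)$ and $a\nabla q=-\omega^2\bv\in W^{1,2}_0$, so
\begin{equation}\label{neu}
\int_\Omega a\nabla q\cdot\nabla h\dx=\omega^2\int_\Omega qh\dx\quad\text{for all }h\in W^{1,2}(\Omega).
\end{equation}
We shall prove that $q=0$. This gives $\bv=\bm0$, a contradiction.

\subsection{The plane and the half-plane}

Let $\zeta_0=\vr_\infty$ outside $B_{R_0}$. The velocity is not known to be bounded, so the set $E=\{\vr(t)\ne\vr_\infty\}$ may be unbounded. It is, however, very thin at infinity. In the plane, $\|\bu\|_{L^p}\le C\sqrt p\,\|\bu\|_{W^{1,2}}$ for $p\ge2$. Lemma \ref{lDL}(b) therefore gives $\|X_t-{\rm id}\|_{L^p}\le C\sqrt p$, and
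\[
|E\setminus B_R|\le\big|\{|X_t-{\rm id}|\ge R-R_0\}\big|\le\Big(\frac{C\sqrt p}{R-R_0}\Big)^p .
\]
Choosing $p$ to be a small multiple of $R^2$, we find $c>0$ such that
\begin{equation}\label{tail}
|E\setminus B_R|\le Ce^{-cR^2}\quad\text{for all }R>0 .
\end{equation}
In a half-plane we reflect $a$ and $q$ evenly. By (\ref{neu}) this produces a solution on $\R^2$, and (\ref{tail}) is preserved. Case (a) is thus a consequence of the next result.

\begin{prop}\label{pplane}
Let $a$ be measurable on $\R^2$, bounded above and below by positive constants, and equal to a constant $a_\infty$ outside a set $E$ satisfying (\ref{tail}). If $\omega>0$ and $q\in W^{1,2}(\R^2)$ solves $\dv(a\nabla q)+\omega^2q=0$, then $q=0$.
\end{prop}

\begin{proof}
We show that $q$ decays faster than the three-spheres inequality allows. Assume that $\|q\|_{W^{1,2}}\le1$, and put $k^2=\omega^2/a_\infty$. The function $q_\delta=q*j_\delta$, $0<\delta\le1$, satisfies
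\[
(\Delta+k^2)q_\delta=g,\qquad g=\dv\big((1-a/a_\infty)\nabla q\big)*j_\delta .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{g}
|g(x)|\le C\delta^{-3}|E\cap B_\delta(x)|^{1/2}\|\nabla q\|_{L^2(B_\delta(x))} .
\end{equation}

\emph{Step 1: $q_\delta$ is a Schwartz function.}
The derivatives of $g$ obey bounds similar to (\ref{g}), so $g$ is a Schwartz function by (\ref{tail}). We have $\widehat g=(k^2-|\xi|^2)\widehat{q_\delta}$ with $\widehat{q_\delta}\in L^2$. This forces $\widehat g$ to vanish on the circle $|\xi|=k$. The quotient $\widehat g/(k^2-|\xi|^2)$ is then a Schwartz function.

\emph{Step 2: weighted bounds.}
For $R\ge2$ and $\tau\ge1$ let $w=\max(1,|x|/R)^\tau$ and $w_N=\min(w,N)$. Then $|\nabla w_N|\le\tau w_N$. Testing the equation with $w_N^2q$ gives $\|w_N\nabla q\|\le C\tau\|w_Nq\|$. Consequently,
\[
\|w_N(q-q_\delta)\|\le\delta e^{\tau\delta}\|w_N\nabla q\|\le C\tau\delta e^{\tau\delta}\|w_Nq\| .
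\]
Take $\delta=c_0/\tau$, with $c_0$ so small that the last factor $C\tau\delta e^{\tau\delta}$ is at most $\frac12$. Letting $N\to\infty$ and using Step 1, we obtain
\begin{equation}\label{wq}
\|wq\|\le2\|wq_\delta\|<\infty,\qquad \|w\nabla q\|\le C\tau\|wq_\delta\| .
\end{equation}
Here and below, the constants do not depend on $R$ or $\tau$.

\emph{Step 3: decay.}
Let $\chi$ vanish in $B_{R-1}$ and equal one outside $B_R$, with first and second derivatives bounded independently of $R$. We apply Lemma \ref{lCar} to $\chi q_\delta$ and divide by $R^\tau$. Since $w=1$ in $B_R$, this gives
\[
\|wq_\delta\|\le CR+C\big\||x|wg\big\|_{L^2(\{|x|>R-1\})} .
\]
The weight $w$ varies by a bounded factor on discs of radius $\delta$. By (\ref{g}), (\ref{tail}) and (\ref{wq}), there is $c_1>0$ such that
\[
\big\||x|wg\big\|_{L^2(\{|x|>R-1\})}\le C\delta^{-2}e^{-c_1R^2}\|w\nabla q\|\le C\tau^3e^{-c_1R^2}\|wq_\delta\| .
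\]
Choose $\tau=e^{c_1R^2/4}$. For large $R$ the last term is absorbed, and $\|wq\|\le CR$. Hence
\begin{equation}\label{decay}
\|q\|_{L^2(\{|x|>2R\})}\le CR\,2^{-\tau},\qquad \tau=e^{c_1R^2/4}.
\end{equation}

\emph{Step 4: propagation of smallness.}
Put $m(x)=\|q\|_{L^2(B_1(x))}\le1$. By Lemma \ref{lUC}(c), $m(y)\le Cm(x)^\theta$ whenever $|x-y|\le1$. By iteration,
\[
m(y)\le C'm(x)^{\theta^n}\quad\text{whenever }|x-y|\le n,
\]
with $C'$ independent of $n$. Fix $y$. For large integers $R$ take $|x|=2R+1$ and $n=3R$. Then (\ref{decay}) gives
\[
m(y)\le C'\big(CR\,2^{-\tau}\big)^{\theta^{3R}} .
\]
The right-hand side tends to zero as $R\to\infty$, because $\tau\theta^{3R}\to\infty$. Thus $q=0$.
\end{proof}

\subsection{Domains with a corner}

Let the vertex be the origin, and let $\Omega\cap B_{r_0}=\Sigma\cap B_{r_0}$, where $\Sigma$ is a sector of aperture $\alpha$. Put $K=\vr^\star/\vr_\star$ and
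\[
\beta=\frac{\pi}{\alpha\sqrt K}>2 .
\]
By De Giorgi's theorem for the Neumann problem (\ref{neu}), $q$ is continuous up to the boundary. Since $|\nabla q|\le C|\bv|$, Hardy's inequality gives $\nabla q/\dist(\cdot,\partial\Omega)\in L^2$ near the corner. Hence each compact part of a side of $\Sigma$ is approached by parallel segments on which $\int|\nabla q|^2\to0$. It follows that $q$ is constant on both sides, and by continuity this constant is $q(0)$.

Therefore $z=(q-q(0))1_\Sigma$ belongs to $W^{1,2}(B_{r_0})$. We extend $a$ outside $\Sigma$ by the constant $1/\vr_\star$. Then (\ref{neu}) says that
\begin{equation}\label{z}
-\dv(a\nabla z)=\omega^2q1_\Sigma\quad\text{in }B_{r_0}.
\end{equation}
If $q(0)=0$, the right-hand side is $\omega^2z$. As $z$ vanishes outside $\Sigma$, Lemma \ref{lUC}(c) gives $z=0$ in $B_{r_0}$, and then $q=0$ in $\Omega$.

Suppose that $q(0)\ne0$. After changing the sign of $\bv$ and decreasing $r_0$, we may assume that $\omega^2q\ge c_2>0$ in $\Sigma\cap B_{r_0}$. Then $z$ is a supersolution, and $y=\max(-z,0)$ is a subsolution that vanishes outside $\Sigma$.

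We estimate $D(r)=\int_{B_r}a|\nabla y|^2\dx$ in the manner of Piccinini and Spagnolo \cite{PS}. Let $\partial_\ell$ denote the derivative along circles. Wirtinger's inequality on an arc of length $\alpha r$ gives
\[
\int_{\partial B_r}ay^2\le K\Big(\frac{\alpha r}\pi\Big)^2\int_{\partial B_r}a|\partial_\ell y|^2 .
\]
Hence, for a.a. $r$,
\[
D(r)\le\int_{\partial B_r}ay\,\partial_ry\le\frac r\beta\Big(\int_{\partial B_r}a|\partial_\ell y|^2\Big)^{1/2}\Big(\int_{\partial B_r}a|\partial_ry|^2\Big)^{1/2}\le\frac r{2\beta}D'(r).
\]
So $D(r)\le Cr^{2\beta}$. By Poincar\'e's inequality and the local maximum principle \cite[Theorem 8.17]{GT}, there is $C_1$ such that $y\le C_1r^\beta$ in $B_{4r}$ for all small $r$.

Let $h\in W^{1,2}_0(B_{4r})$ solve $-\dv(a\nabla h)=1_{\Sigma\cap B_r}$. By (\ref{z}) and the comparison principle,
\begin{equation}\label{comp}
z+C_1r^\beta\ge c_2h\ge0\quad\text{in }B_{4r}.
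\end{equation}
By scaling,
\[
\int_{\Sigma\cap B_r}h\dx=\int_{B_{4r}}a|\nabla h|^2\dx\ge cr^4 .
\]
The weak Harnack inequality \cite[Theorem 8.18]{GT} then gives $h\ge cr^2$ in $B_r$. On $B_r\setminus\Sigma$ we have $z=0$, so (\ref{comp}) yields $r^2\le Cr^\beta$. This is impossible for small $r$, because $\beta>2$. Theorem \ref{thm2} is proved.

\section{Entropies with null range. Proof of Theorem \ref{thm3}}\label{s7}

The flow in Lemma \ref{lDL}(b) preserves measure, so $\vr(t)$ has null range for every $t$. We fix $t$, write $\vr=\vr(t)$, and show again that there are no modes.

The idea is as follows. For a mode, $\vr\bv$ is a gradient. Across an interface between two phases, the tangential part of $\vr\bv$ is therefore continuous, and so is that of $\bv\in W^{1,2}$. Both must vanish, and the interface cannot generate vorticity. The next lemma gives this conclusion without any regularity of the interfaces. Its proof adapts the classical argument showing that a Sobolev function has zero gradient on the preimage of a null set.

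\begin{lm}\label{lcurl}
If $\vr$ has null range, then every mode $\bv$ of $\vr$ satisfies $\partial_iv_j=\partial_jv_i$ for all $i,j$, and
\begin{equation}\label{schr}
\Delta\bv+\omega^2\vr\bv=\bm0\quad\text{in }\Omega .
\end{equation}
\end{lm}

\begin{proof}
Fix $i\ne j$ and put $\bm b=v_j\bm e_i-v_i\bm e_j$. Then $\dv\bm b=\partial_iv_j-\partial_jv_i$. Since $\vr\bv$ is a gradient by (\ref{mode}), we have $\dv(\vr\bm b)=0$ in $\Omega$.

Let $N\subset\R$ be a compact null set, and put
\[
B_n(z)=\int_0^z\big(1-n\dist(\sigma,N)\big)_+\,{\rm d}\sigma .
\]
Then $B_n\in C^1$ and $B_n\to0$ uniformly. Moreover $0\le B_n'\le1$ and $B_n'\to1_N$ pointwise. We apply Lemma \ref{lDL}(c) with $B_n$ and let $n\to\infty$. The result is
\[
\vr\,1_N(\vr)\dv\bm b=0\quad\text{a.e. in }\Omega .
\]
By inner regularity of the distribution of $\vr$ on bounded sets, countably many sets of the form $\{\vr\in N\}$ cover almost all of $\Omega$. Hence $\dv\bm b=0$. It follows that $\Delta\bv=\nabla\dv\bv$, and (\ref{schr}) is a consequence of (\ref{mode}).
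\end{proof}

The rough coefficient has thus moved from the principal part of the equation to the term of order zero.

\subsection{Domains with a flat piece of boundary}

We use a device familiar from Schiffer's overdetermined problem. Choose coordinates in which $\Omega\cap B=B\cap\{x_d>0\}$ for a ball $B$ centred on $\partial\Omega$. Let $\bv$ be a mode, extended by zero. It lies in $W^{1,2}(\R^d)$, and by Lemma \ref{lcurl} its gradient is symmetric on all of $\R^d$. Hence, with $q=\dv\bv\in W^{1,2}(\Omega)$,
\[
\Delta v_1=\partial_1(q1_\Omega)\quad\text{in }{\cal D}'(\R^d).
\]
The direction $x_1$ is tangent to the flat piece. So in $B$, as well as in $\Omega$, the right-hand side equals $1_\Omega\partial_1q=-\omega^2\vr v_1$.

Thus $\Delta v_1+\omega^2\vr v_1=0$ in the connected open set $\Omega\cup B$, and $v_1$ vanishes in the lower half of $B$. By Lemma \ref{lUC}(a), $v_1=0$. Then $\partial_1\bv=\nabla v_1=\bm0$ in $\R^d$. Since $\bv\in L^2(\R^d)$, this forces $\bv=\bm0$, a contradiction. Case (a) follows.

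\subsection{The whole space}

For $d=2$, case (b) is contained in Theorem \ref{thm2}. Let $d=3$, and let $\zeta_0=\vr_\infty$ outside a bounded set. By Lemma \ref{lDL}(b), the bounded function $V=\omega^2(\vr-\vr_\infty)$ vanishes outside a set of finite measure. By (\ref{schr}), each component of a mode belongs to $W^{1,2}(\R^3)$ and solves
\[
\Delta v_i+\omega^2\vr_\infty v_i+Vv_i=0 .
\]
Lemma \ref{lUC}(b) gives $\bv=\bm0$. So there are no modes, and $\Phi=0$ by Theorem \ref{thm1}(iii). This completes the proof of Theorem \ref{thm3}.

\end{document}
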